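# Curved strands algebras and the full knot Floer complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ozsváth and Szabó computed the $UV=0$ specialization of the knot Floer complex, with coefficients mod 2, as a tensor product of bimodules associated to the pieces of a knot diagram. We give such a computation for the unspecialized complex over $\mathbb Z[U,V]$, and for its analogue for links. It uses an algebra of strands on a cylinder, with a curvature in which a strand travels once around the cylinder. For a knot, the resulting complex retracts onto one generated by Kauffman states.

## 1. Introduction

This paper gives a bordered computation of the knot Floer complex with integer coefficients and with no relation between its two variables.

Link Floer homology associates to an oriented $\ell$-component link $L\subset S^3$ a graded complex $\mathrm{CFL}(L)$, over a polynomial ring with two variables for each component. For a knot $K$ we write $\mathrm{CFK}(K)$, and the ring is $\mathbb Z[U,V]$. We use the integral theory of [MOST], whose reduction mod 2 is the holomorphic theory by [MOS].

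In [OS2], Ozsváth and Szabó proved that $\mathrm{CFK}(K)/(2,UV)$ is computed by their algebraic complex from [OS1]. That complex is assembled from local bimodules and is generated by Kauffman states. The quotient discards the terms divisible by $UV$, which enter the definition of $\Upsilon_K$ and the formulas for correction terms of surgeries; see [Ha].

Let $D$ be a plat diagram of $L$. From bottom to top, it consists of $n$ cups, a braid on $2n$ strands with $c$ crossings, and $n$ caps. To each horizontal slice we associate a curved differential graded algebra. We then associate

- to the cups, a type $D$ structure $X_0$ with $n+1$ generators;
- to the $t$-th crossing, a type $DA$ bimodule $Y_t$, whose generators are of four types corresponding to the quadrants at the crossing;
- to the caps, a module $M$.

The constructions are combinatorial. After identifying the $V$-variables that belong to the same component of $L$, we obtain a chain complex
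$$C(D)=M\boxtimes Y_c\boxtimes\cdots\boxtimes Y_1\boxtimes X_0 .$$

**Theorem 1.1.** *For any plat diagram $D$ of an oriented $\ell$-component link $L$, the complex $C(D)$ is homotopy equivalent to $\mathrm{CFL}(L)$ over the integral polynomial ring in $2\ell$ variables. The equivalence respects the relative Maslov and Alexander gradings.*

**Theorem 1.2.** *If $D$ represents a knot $K$, then $C(D)$ deformation retracts onto a complex freely generated over $\mathbb Z[U,V]$ by the Kauffman states of $D$. This complex is homotopy equivalent to $\mathrm{CFK}(K)$.*

By [OS2], the complex of Theorem 1.2 reduces modulo $(2,UV)$ to that of [OS1], up to homotopy.

The closest earlier work is the pong algebra of Ozsváth and Szabó [OS3], introduced as a step towards an invariant over $\mathbb Z[U,V]$; see also [Kh]. I know of no computation of $\mathrm{CFK}$ from it. Our algebra is its cylindrical counterpart, and our curvature is suggested by the polynomial generator in its homology. Cylindrical strands algebras appear in [MR] and [ALR], and the differential nil-Coxeter algebra in [Kv] and [DM].

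Grid diagrams were sliced in [LOT] in the planar case. They were sliced again by Petkova and Vértesi [PV], whose theory recovers $\mathrm{HFK}^-$ mod 2. For knots of thickness one, Sorya [So] recovers the full complex from its $UV=0$ quotient.

We prove Theorem 1.1 by comparison with grid diagrams. An annular piece of a toroidal grid has a curved type $D$ structure. One can add a crossing to such a piece by stabilizing it and exchanging columns. Stabilization is handled by a rigidity argument, in which the curvature determines the differential (Proposition 4.3). The exchange of columns is identified with a crossing bimodule by a short exact sequence with contractible middle term (Proposition 6.3).

### 1.1. Organization

Section 2 introduces the grid diagrams and Section 3 the algebra. Type $D$ structures are constructed in Section 4. Section 5 contains the module $M$ and the pairing theorem, and Section 6 the crossing bimodules. The two theorems are proved in Section 7. Section 8 comments on their scope.

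## 2. Grid diagrams

### 2.1. Toroidal grids

A toroidal grid has $N$ horizontal *circles* and $N$ vertical circles, which we call *lines*. States, domains and empty rectangles are as in [MOST]. A rectangle from $\sigma$ to $\tau$ has points of $\sigma$ at its lower left and upper right corners. The index $\mu(\phi)$ of a domain is the sum of its average multiplicities at the points of $\sigma$ and of $\tau$.

We use three standard facts.

**(G1)** A composite of two empty rectangles is either a row or a column, with one such decomposition, or else has exactly two decompositions. In the second case, either they consist of the same rectangles in the two orders, or the domain is a hexagon cut in two ways [MOST, Section 2].

**(G2)** The index is additive, and a non-negative domain $\phi$ is a composite of $\mu(\phi)$ empty rectangles [Sa1].

**(G3)** A *sign assignment* gives each empty rectangle a sign, so that the two decompositions in (G1) have opposite products, rows have product $+1$, and columns have product $-1$. Any two sign assignments differ by changing the signs of some states [MOST, Theorem 4.2].

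Following Gallais [Ga], we obtain signs from the real Clifford algebra on anticommuting $e_1,\dots,e_N$ with $e_a^2=1$. Let $t_{ab}=(e_a-e_b)/\sqrt2$. These elements and $-1$ generate a double cover $\Pi_N$ of the symmetric group. Permutations act on the right, and $|g|$ denotes parity, so that
$$t_{ab}\,g=(-1)^{|g|}\,g\,t_{ag,\,bg}.$$

Number the circles from bottom to top, and number the lines. A state, taken with a sign, is an element $\sigma\in\Pi_N$ sending circles to lines. A rectangle with bottom circle $a$ and top circle $b$ sends $\sigma$ to $t_{ab}\sigma$. This is a sign assignment, because disjoint transpositions anticommute and
$$t_{ab}^2=1,\qquad t_{ba}t_{ab}=-1,\qquad t_{ab}t_{bc}=-t_{ac}t_{ab}=-t_{bc}t_{ac},$$
along with the reverses of the last identities.

Give every square its own variable, and let $z^\phi$ be the monomial of a domain $\phi$. The operator $\partial$ counting empty rectangles then satisfies
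$$\partial^2=\sum_{\text{rows}}z^{\text{row}}-\sum_{\text{columns}}z^{\text{column}}.\tag{2.1}$$

In a grid diagram for $L$, give each $O$ its own $U$-variable, give all the $X$'s on a component a common $V$-variable, and set the other variables to $1$. Regard this complex as a module over the $V$-variables and one $U$-variable from each component. This is $\mathrm{CFL}(L)$. Its Alexander graded summands are the filtration levels of the complex in [MOST], so its quasi-isomorphism type is a link invariant by [MOST, Theorem 1.2].

### 2.2. Annular grids

Fix $n\ge1$, and let $\mathbb T=\mathbb R/\mathbb Z$. An *annular grid* $\Gamma$ consists of $N>n$ vertical lines and $N-n$ horizontal circles in $\mathbb T\times[0,1]$. It has two *boundary rows*, and its other rows are *inner*.

We *close it up* to a toroidal grid by gluing in an annulus with $n$ further circles, the *test circles*. These are numbered $1,\dots,n$, and the circles of $\Gamma$ are numbered $n+1,\dots,N$.

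A state $x$ of $\Gamma$ has one point on each of its circles, on distinct lines. The other $n$ lines are *free*. A *partial rectangle* is a non-empty intersection of $\Gamma$ with an empty rectangle of the closed grid. If its left and right sides lie on lines $i$ and $j$, it has one of the following forms.

| | Lines $i$ and $j$ | Region between them | Motion of the free lines |
|---|---|---|---|
| (a) | both occupied, $i$ lower | between the two points | none |
| (b) | both occupied, $i$ higher | above the first point and below the second | none |
| (c) | only $i$ occupied | above the point | from $j$ leftwards to $i$ |
| (d) | only $j$ occupied | below the point | from $i$ rightwards to $j$ |
| (e) | both free | the whole strip | both of these motions |

The region has no point of $x$ in its interior. In case (b), no free line lies between $i$ and $j$.

A *marked annular grid* $G$ has, in addition, *markings* in some squares and *red points* in $\mathbb T$, each labelled $O$ or $X$. We require that

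- each inner row has one $O$ and one $X$, and the boundary rows are unmarked;
- each column has one $O$ and one $X$, counting both markings and red points.

There are then $2n+2$ red points. Draw them on the top boundary, cut along a fixed line, and join each $O$ to the $X$ in its row and the $X$ in its column, with vertical segments passing over horizontal ones. This is the tangle of $G$.

## 3. Algebra

### 3.1. Algebraic framework

Our algebras have many idempotents. We write $A(s,s')$ for the part from $s$ to $s'$, and multiply from left to right.

Let $W$ be an even central cycle. A *type $D$ structure with curvature $W$* consists of finitely many generators $x$, each with an idempotent $s_x$ and a parity, and elements $\mathbf a_{xy}\in A(s_x,s_y)$ of parity $|x|+|y|+1$, such that
$$d\mathbf a_{xz}+\sum_y(-1)^{|\mathbf a_{xy}|}\mathbf a_{xy}\mathbf a_{yz}=\delta_{xz}W.\tag{3.1}$$
Equivalently, the left module $\bigoplus_xA(\cdot,s_x)$ has a differential with square $W$. For a right module $M$, the differential on $M\boxtimes X$ is
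$$m\otimes x\longmapsto \partial m\otimes x+(-1)^{|m|}\sum_y m\,\mathbf a_{xy}\otimes y .$$
Curved $DA$ bimodules are as in [OS2, Section 3.1], with Koszul signs. We do not require them to be unital.

Let $E$ be any left module whose differential has square $W$. For a type $D$ structure $Y$ with curvature $W$, the module maps $\operatorname{Mor}(Y,E)$ form a chain complex, and this construction is exact in $E$.

We say that $X$ *represents* $E$ if some chain map $X\to E$ induces a quasi-isomorphism $\operatorname{Mor}(Y,X)\to\operatorname{Mor}(Y,E)$ for every such $Y$. By the Yoneda lemma, $E$ determines $X$ up to homotopy equivalence.

When gradings are present, all objects are graded and all maps are homogeneous. We suppress overall shifts of degree and parity.

### 3.2. Strands on a cylinder

A *configuration* is a tuple $s=(s_1,\dots,s_n)$ of distinct points of $\mathbb T$. A *diagram* $f$ from $s$ to $s'$ is a $\mathbb Z$-equivariant bijection between their preimages in $\mathbb R$. A *crossing* is a pair $\eta<\eta'$ with $f(\eta)>f(\eta')$, up to translation. Let $\operatorname{cr}(f)$ be the number of crossings.

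The group $\mathcal N(s,s')$ is generated by symbols $[f,g]$, where $g\in\Pi_n$ lifts the permutation of $f$, subject to $[f,-g]=-[f,g]$. Set
$$[f,g][f',g']=[f'\circ f,\;gg']$$
if crossing numbers add, and let the product be zero otherwise. The parity of $[f,g]$ is $|g|$.

We check identities in $\mathcal N$ on a *test module* $T$. The group $T(s)$ is generated by pairs $(\eta,\pi)=-(\eta,-\pi)$, where $\pi\in\Pi_n$ and $\eta_a\in\mathbb R$ lifts $s_{a\pi}$. We picture $\eta_a$ on the $a$-th test circle.

Put $(\eta,\pi)[f,g]=(f(\eta),\pi g)$ if, in each crossing of $f$, the point that starts on the left lies on the higher circle. Otherwise the product is zero. This is an action, since a pair that crosses twice violates the condition once.

The action is faithful. Indeed, $f$ acts non-trivially if its strands are placed on the circles in increasing order of displacement, and distinct diagrams give distinct values of $f(\eta)$.

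Let $\partial$ on $T$ count empty rectangles between test circles $a<b$. A rectangle adds its width to $\eta_a$, subtracts it from $\eta_b$, and replaces $\pi$ by $t_{ab}\pi$.

Finally, let $\omega_\pm=\sum_a[f_a^\pm,1]$, where $f_a^\pm$ translates the $a$-th point by $\pm1$ and fixes the others.

**Lemma 3.1.** *There is a unique differential $d$ on $\mathcal N$ such that*
$$\partial(m\mathbf a)=(\partial m)\mathbf a+(-1)^{|m|}m\,d\mathbf a .$$
*It sends a diagram to a signed sum of resolutions, each with one crossing fewer. The elements $\omega_\pm$ are central cycles.*

**Proof.** The algebra is generated by crossingless diagrams and by the elements $[\tau,t_{ji}]$, where $\tau$ exchanges $s_i$ with the next point $s_j$ to its right. Crossingless diagrams commute with $\partial$.

For $\tau$, add one row to the test circles to make an $n\times n$ toroidal grid. Consider the terms of (2.1) that meet the added row exactly in the square between $s_i$ and $s_j$. Rectangles of this kind act by $m\mapsto(-1)^{|m|}m[\tau,t_{ij}]$, and the only annulus of this kind is a column. This gives the required identity with $d[\tau,t_{ji}]=1$.

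By faithfulness, $d$ is a well-defined derivation. Its square vanishes because it vanishes on generators.

The element $\omega_+$ acts by adding $1$ to $\eta_n$, and $\omega_-$ by subtracting $1$ from $\eta_1$. These operators commute with $\partial$ and with the action. ∎

### 3.3. The bordered algebras

Let $R=\mathbb Z[U_0,V_0,\dots,U_n,V_n]$. We sometimes enlarge $R$ by further $U$-variables. Let $R'$ be obtained from $R$ by inverting the variables and adjoining their square roots.

Fix red points $1,\dots,2n+2$ in cyclic order on $\mathbb T$. Assign to them the $2n+2$ variables $U_j,V_j$ in some order, and call the variable at $q$ $u_q$. From now on, configurations avoid the red points.

For a diagram $f$, let $c_q(f)$ be the number of strands in $\mathbb R$ that pass a fixed lift of $q$. Define $A\subset\mathcal N\otimes R'$ to be the $R$-span of the elements
$$\Big(\prod_q u_q^{c_q(f)/2}\Big)[f,g].$$
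Straightening a composite or resolving a crossing lowers each $c_q$ by a non-negative even integer. So $A$ is a differential subalgebra. Its curvature is
$$W=\Omega_++\Omega_--\sum_{j=0}^nU_jV_j,\qquad\text{where}\quad \Omega_\pm=\Big(\prod_qu_q^{1/2}\Big)\omega_\pm .$$

Let $I_i$ be the interval between red points $i$ and $i+1$, with indices mod $2n+2$. Configurations with the same number of points in each interval are isomorphic in $A$. A configuration is *reduced* if no interval contains two of its points. If $s$ is not reduced, its identity is a boundary in $A(s,s)$.

### 3.4. Gradings

Degrees lie in $\mathbb Q\oplus\mathbb Q^{n+1}$. If $\epsilon_0,\dots,\epsilon_n$ is the standard basis of $\mathbb Q^{n+1}$, set
$$\deg[f,g]=(\operatorname{cr}f,0),\qquad \deg U_j=(-1,-\epsilon_j),\qquad\deg V_j=(-1,\epsilon_j).$$
Any additional $U$-variable has the degree of some $U_j$. Differentials have degree $(-1,0)$, and $W$ has degree $(-2,0)$.

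Call the first coordinate $\Delta$. Summing the other coordinates over each link component gives the Alexander gradings, and the sum of all coordinates is the Maslov grading. The *weight* $\operatorname{wt}(\mathbf a)$ of a monomial times $[f,g]$ is the exponent vector of the monomial.

**Lemma 3.2.** *Each $A(s,s')$ has finite rank in each $\Delta$-degree.*

**Proof.** Let the strands have displacements $d_a$. Two strands cross at most $|d_a|+|d_b|+1$ times, and a strand passes at least $(2n+2)(|d_a|-1)$ red points. Hence $\Delta\le -2\sum_a|d_a|+\text{const}$. ∎

## 4. Type $D$ modules

### 4.1. Construction

For each state $x$ of an annular grid $\Gamma$, choose an extension $\hat x\in\Pi_N$ to the closed grid. This orders the free lines into a configuration $s_x$.

A partial rectangle $\rho$ from $x$ to $y$, with left side on line $i$ and right side on line $j$, determines a diagram $f_\rho$ by the table in Section 2.2. Put
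$$\mathbf a_\rho=\big[f_\rho,\ (-1)^{|\hat x|}\,\hat x\,t_{ij}\,\hat y^{-1}\big],\qquad \mathbf a_{xy}=\sum_\rho z^\rho\,\mathbf a_\rho .$$
The second entry of $\mathbf a_\rho$ fixes the circles of $\Gamma$, so it lies in $\Pi_n$.

**Proposition 4.1.** *These coefficients define a type $D$ structure $X(\Gamma)$ over $\mathcal N\otimes\mathbb Z[z]$, with curvature*
$$W_\Gamma=z^{\rm bottom}\omega_++z^{\rm top}\omega_-+\sum_{\text{inner rows}}z^{\rm row}-\sum_{\text{columns}}z^{\rm column}.$$

**Proof.** Identify $(\eta,\pi)\otimes x$ with the closed state $\pi\hat x$, together with the lifts $\eta$. The diagram $f_\rho$ acts non-trivially exactly when $\rho$ extends to an empty rectangle starting at $\pi\hat x$. The resulting signed state is $(-1)^{|\pi\hat x|}\pi\hat x\,t_{ij}$, which is the one prescribed in Section 2.1.

So $T\boxtimes X(\Gamma)$ is the rectangle complex of the closed grid. A domain is recorded by its monomial in $\Gamma$ and its effect on $\eta$, and these data determine it.

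Now apply (2.1). The rows between test circles give $\partial_T^2$. The two rows containing the boundary of $\Gamma$ give the first two terms of $W_\Gamma$. Faithfulness of $T$ gives (3.1). ∎

For a marked grid $G$, assign a variable to each marking, so that every inner row and every column has total degree $(-2,0)$. Specialize the square variables as follows:

- a marked square gets the variable of its marking;
- a boundary square gets $\prod u_q^{1/2}$, over the red points of its column;
- all other squares get $1$.

The table shows that the coefficients then lie in $A$. Call the result $X(G)$. All marked grids used below have curvature $W$.

To grade $X(G)$, lift the points of $x$ to $\eta_a\in\mathbb R$, and lift each marking $q$ to $\mathbb R$. Let $\varepsilon(q,a)$ be $1$ or $-1$ according as $q$ is above or below circle $a$. Set
$$\gamma_q(\eta)=\tfrac12\sum_a\varepsilon(q,a)\lfloor\eta_a-q\rfloor,\qquad
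\deg x=\Big(\sum_{a<b}\lfloor\eta_b-\eta_a\rfloor,\,0\Big)-\sum_q\gamma_q(\eta)\deg q.\tag{4.1}$$
The condition on rows makes this independent of the lifts $\eta_a$.

For a partial rectangle spanning $m$ columns, split $\deg(z^\rho\mathbf a_\rho)+\deg y-\deg x$ into two parts. Crossings and the first term of (4.1) contribute $-1$ in case (a), $m-1$ in cases (c) and (d), and $2m-1$ in cases (b) and (e). Variables and the second term contribute $0$, $(-m,0)$ and $(-2m,0)$ respectively. The total is always $(-1,0)$.

The cups give the simplest example. Let $G_0$ have one circle, and one line in each of $I_0,I_2,\dots,I_{2n}$. Red points $2j-1,2j$ carry $U_j,V_j$ for $1\le j\le n$, and red points $2n+1,2n+2$ carry $U_0,V_0$, each pair in either order. We define
$$X_0=X(G_0).$$
Its tangle consists of the $n$ cups of the plat and one auxiliary cup on their right.

### 4.2. Rigidity

**Lemma 4.2.** *Suppose that integers $\kappa(\rho)$ make $\sum\kappa(\rho)z^\rho\mathbf a_\rho$ a type $D$ structure with curvature $W_\Gamma$. Then it is obtained from $X(\Gamma)$ by changing the signs of some generators.*

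**Proof.** Extend $\kappa$ to the empty rectangles of the closed grid, with value $1$ on those that miss $\Gamma$. Tensoring with $T$ shows that the product of the values of $\kappa$ is the same on the two decompositions in (G1), and is $1$ on a row or column. In particular, $\kappa=\pm1$ on rectangles of width one.

Let $r$ be wider. Among the points of its initial state on lines strictly between its sides, take the first one above its top edge. This point and the upper left corner of $r$ span an empty rectangle $r'$ that follows $r$. The other decomposition of their composite consists of two rectangles narrower than $r$. By induction $\kappa(r)\kappa(r')=\pm1$, so $\kappa(r)=\pm1$.

By (G3), $\kappa$ comes from a change of signs on closed states. Rectangles missing $\Gamma$ connect any two closed states with the same restriction to $\Gamma$. So the sign depends only on that restriction. ∎

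Here is a first application. For $\mathbf a=[f,g]$, put
$$\mathbf a^*=[f^*,(-1)^{|g|}g^{-1}],\qquad f^*(\eta)=-f^{-1}(-\eta).$$
Then $(\mathbf a\mathbf b)^*=\mathbf b^*\mathbf a^*$ and $\omega_\pm^*=\omega_\pm$. Also $(d\mathbf a)^*=(-1)^{|\mathbf a|-1}d(\mathbf a^*)$, as one checks on generators.

It follows that the transposed matrix $(\mathbf a_{xy}^*)$ again satisfies (3.1). This gives a duality $X\mapsto X^*$ onto type $D$ structures for the reflected red points. It preserves homotopy equivalences and cones.

Reflection in a vertical line takes a partial rectangle with diagram $f$ to one in the reverse direction with diagram $f^*$. So Lemma 4.2 gives, for the reflected grid $\overline G$,
$$X(G)^*\cong X(\overline G).\tag{4.2}$$

### 4.3. Stabilization

To *stabilize* $G$, split a column by a new line $\lambda$, with its $O$ on one side and its $X$ on the other. Either may be a red point. Then double the top circle, and mark the two squares of the new row adjacent to $\lambda$ so as to obtain a marked annular grid $G'$.

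The new $X$ gets the variable of the old $X$. If the old $O$ has variable $U$, the new $O$ gets a new variable $U'$ of the same degree. The tangle and the curvature are unchanged.

**Proposition 4.3.** $X(G')\simeq\operatorname{Cone}\big(U'-U\colon X(G)[U']\to X(G)[U']\big)$.

The reduced differential in the proof has the form of the quasi-stabilization formula of [MO].

**Proof.** We work with the underlying grids $\Gamma$ and $\Gamma'$. Outside the new row, keep a variable for every square. A square of $\Gamma$ in the split column carries the product of the variables of its halves. Let $p_L,p_R$ be the products over the two half columns.

In the new row, give the squares to the left and right of $\lambda$ variables $b_L,b_R$, and set the others to $1$. The curvature is then
$$W_\Gamma+(b_L-p_R)(b_R-p_L).$$

Call a state *surviving* if its point on one of the two doubled circles lies on $\lambda$. Each state of $\Gamma$ gives two surviving states, of opposite parities. The other states are paired by rectangles in the new row that avoid $\lambda$, and these have invertible coefficients.

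*Step 1: an index formula.* Let $\phi$ be a domain between surviving closed states. Assume it is non-negative outside the new row, and has multiplicities $m_L,m_R\ge0$ at $b_L,b_R$.

Outside the new row, the multiplicities on the two sides of $\lambda$ differ by a constant $j$. Deleting the new row and taking the smaller of these multiplicities gives a non-negative domain $\bar\phi$ for $\Gamma$. We claim that
$$\mu(\phi)=\mu(\bar\phi)+|j|+m_L+m_R.\tag{4.3}$$

Composing with a rectangle in the new row that has a side on $\lambda$ adds one to both sides. So we may assume that both states meet $\lambda$ on the lower doubled circle. The multiplicities in the new row then differ from those in the row below by a constant.

Hence, in each state, the two points on the doubled circles contribute $(m_L+m_R)/2$ more than the single point left after deleting the row. The excess $|j|$ on one half column contributes a further $|j|/2$ for each state. This proves (4.3).

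*Step 2: cancellation.* Write the block of the differential from the sources of the paired states to their targets as $J+J'$, where $J$ is the pairing. Every rectangle in $J'$ covers a square outside the new row.

After tensoring with $T$, a term of $(J^{-1}J')^m$ is therefore a domain of index zero, with total multiplicity at least $m$ outside the new row. It has the non-negativity required in Step 1. Compose it at both ends with fixed non-negative domains to reach surviving states. Then (4.3) and (G2) bound $m$.

So $J^{-1}J'$ is nilpotent, and $J+J'$ is invertible. The sources and their differentials thus span a contractible submodule, complementary to the span of the surviving states. The quotient $Y$ is homotopy equivalent to $X(\Gamma')$, and its differential is the usual sum over zigzags.

*Step 3: the reduced differential.* Each zigzag gives a domain of index one to which (4.3) applies. So either $\bar\phi$ is an empty rectangle and $j=m_L=m_R=0$, or $\bar\phi=0$ and the monomial is one of $p_L,p_R,b_L,b_R$.

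Name the surviving states $x^0,x^1$, where $x^0$ has the parity of $x$. By parity, terms of the first kind preserve the superscript. Terms of the second kind give arrows $x^0\to x^1$ and $x^1\to x^0$, whose coefficients are linear forms $\theta_x,\theta'_x$ in $p_L,p_R,b_L,b_R$.

The only quadratic monomial in these four quantities that is a monomial in the variables of $\Gamma$ is $p_Lp_R$. So the diagonal part of (3.1) gives
$$\theta_x\theta'_x=b_Lb_R-p_Lb_L-p_Rb_R+\kappa\,p_Lp_R$$
for an integer $\kappa$. This form has rank four unless $\kappa=1$. Hence $\theta_x,\theta_x'$ are $b_L-p_R$ and $b_R-p_L$, up to order and sign.

The arrows preserving each superscript therefore have curvature $W_\Gamma$. By Lemma 4.2, they form two copies of $X(\Gamma)$. The off-diagonal part of (3.1) says that $\theta$ and $\theta'$ are chain maps, and that $\theta_x=\pm\theta_y$ whenever a partial rectangle joins $x$ to $y$. Such rectangles connect all states. So $\theta$ and $\theta'$ are isomorphisms multiplied by the two linear forms.

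After specializing to $G'$, the cancellation takes place over $A$. One linear form becomes $0$ and the other becomes $\pm(U'-U)$. ∎

## 5. The type $A$ module and the pairing theorem

The test circles divide their annulus into rows $0,\dots,n$. Place the red points in these rows as follows:
$$\text{row }0:\ \{2n,\,2n+1\},\qquad \text{row }j:\ \{2j-1,\,2j\}\ \ (0<j<n),\qquad\text{row }n:\ \{2n-1,\,2n+2\}.$$
Rows $1,\dots,n-1$ are the first $n-1$ caps of the plat. Rows $0$ and $n$, together with the auxiliary cup, form a zigzag isotopic to the last cap. The orientation of $L$ determines labels with one $O$ and one $X$ in each row.

Let $M(s)$ be the free $R$-module generated by $\pi\in\Pi_n$, with $-\pi$ identified with the negative of $\pi$. Its differential counts empty rectangles between test circles, weighted by the red points they contain.

A basis element of $A$ acts as on $T$, multiplied by a monomial. The monomial has a factor $u_q$ each time a strand passes rightwards below $q$ or leftwards above $q$.

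The map
$$(\eta,\pi)\longmapsto\Big(\prod_qu_q^{\gamma_q(\eta)}\Big)\pi$$
from $T\otimes R'$ to $M\otimes R'$ intertwines the differentials and the actions. Hence $M$ is a module satisfying the Leibniz rule, and (4.1) grades it. On $M$, the operator $\partial^2+\Omega_++\Omega_-$ is multiplication by $\sum u_qu_{q'}$, summed over the rows $\{q,q'\}$.

**Proposition 5.1.** *Suppose each column of $G$ contains at most one red point. Then $M\boxtimes X(G)$ is the rectangle complex of the toroidal grid diagram obtained by closing up $G$ and placing the red points as above.*

**Proof.** The proof of Proposition 4.1 identifies generators, rectangles and signs. It remains to compare the factors from red points.

In the test annulus, a rectangle covers the region above a strand moving right, and the region below a strand moving left. These are the factors in the action on $M$. In case (b), the rectangle covers the full height of the test annulus, and the two boundary squares supply each factor $u_q$. ∎

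## 6. Bimodules

### 6.1. The bimodule of a crossing

Let $q<q'$ be adjacent red points, with variables $u,v$ in $A$. Let $A'$ be the algebra in which they have variables $v,u$. The following bimodule is modelled on Webster's braiding bimodules [We].

For a diagram $f$ from $t$ to $s$, draw the red line labelled $u$ from $q'$ at the $t$ end to $q$ at the $s$ end. Draw the line labelled $v$ from $q$ to $q'$, and draw the other red lines straight. Multiply $[f,g]$ by the square root of the variable of a red line for each strand whose ends lie on opposite sides of a fixed lift of that line.

Let $B(t,s)\subset\mathcal N(t,s)\otimes R'$ be the $R$-span of these elements. The arguments given for $A$ show that $B$ is a differential $A'$–$A$ bimodule satisfying Lemma 3.2. The curvature $W$ acts in the same way on both sides.

If $s$ has no point between $q$ and $q'$, then $B(\cdot,s)=A'(\cdot,s)$.

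Suppose $s$ has exactly one such point. Let $s^-$ and $s^+$ be obtained by moving it just left of $q$ and just right of $q'$. These moves identify $\mathcal N(\cdot,s^\pm)$ with $\mathcal N(\cdot,s)$. Put $\Lambda=A'(\cdot,s)$ and $\Lambda^\pm=A'(\cdot,s^\pm)$.

**Lemma 6.1.** *The following sequence of left modules is exact:*
$$0\longrightarrow\Lambda\xrightarrow{(v^{1/2},\,-u^{1/2})}\Lambda^-\oplus\Lambda^+\xrightarrow{(u^{1/2},\,v^{1/2})}B(\cdot,s)\longrightarrow0 .$$

**Proof.** For a fixed diagram, each of the four modules is free of rank one over $R$. Consider the strand ending between fixed lifts of $q$ and $q'$. Up to a common factor, the generators are as follows.

| The strand starts | $\Lambda$ | $\Lambda^-$ | $\Lambda^+$ | $B$ |
|---|---|---|---|---|
| left of $q$ | $v^{1/2}$ | $1$ | $(uv)^{1/2}$ | $u^{1/2}$ |
| between $q$ and $q'$ | $1$ | $v^{1/2}$ | $u^{1/2}$ | $(uv)^{1/2}$ |
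| right of $q'$ | $u^{1/2}$ | $(uv)^{1/2}$ | $1$ | $v^{1/2}$ |

The sequence is exact in each row. ∎

This gives a quasi-isomorphism $P_0(s)\to B(\cdot,s)$ from an uncurved type $D$ structure, defined in three cases.

- If $s$ is not reduced, then $B(\cdot,s)$ is contractible, and we take $P_0(s)=0$.
- If $s$ is reduced with no point between $q$ and $q'$, then $P_0(s)$ has one generator $\mathbf S$, with idempotent $s$.
- Otherwise $P_0(s)$ is the cone of the first map in Lemma 6.1. It has generators $\mathbf N,\mathbf W,\mathbf E$, with idempotents $s,s^-,s^+$. We delete $\mathbf W$ or $\mathbf E$ if its idempotent is not reduced, since it then spans a contractible submodule.

**Proposition 6.2.** *The generators of the $P_0(s)$ carry a graded, curved $DA$ bimodule structure $P$, each of whose operations is given by a finite recursion. For every graded type $D$ structure $X$ with curvature $W$, the sums defining $P\boxtimes X$ are finite, and $P\boxtimes X$ represents $B\boxtimes X$.*

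**Proof.** Let $(\mathcal C(t,s),d_0)$ be the cone of $P_0(s)\to B(\cdot,s)$, evaluated at $t$. Grade it by crossing number, with the usual shifts in cones, so that $d_0$ lowers $\operatorname{cr}$ by one. It is an acyclic complex of free $R$-modules, bounded below. Choose an $R$-linear contraction $h$, homogeneous for $\operatorname{cr}$ and for weight.

Let $\mathrm{Bar}$ be the unreduced bar construction of $A$ over $R$. Its differential comes from $d$, multiplication, and insertion of $W$, and has square zero.

A $DA$ structure together with a morphism to $B$ amounts to a map $\varphi$ from inputs $\mathbf g\otimes\mathbf a_1\otimes\dots\otimes\mathbf a_j$ to $\mathcal C$, where $\mathbf g$ is a generator, whose extension $\mathcal D$ to $\mathcal C\otimes\mathrm{Bar}$ has square $W$. Here $\mathcal D$ is the sum of

- the differentials of $A'$, $B$ and $\mathrm{Bar}$;
- the action of $\mathbf a_1$ on $B$;
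- the map $\varphi$, applied $A'$-linearly to initial segments.

The error $\mathcal D^2-W$ is determined by its projection $\mathcal E$ to $\mathcal C$.

Give an input the level $e=\operatorname{cr}\mathbf g+j+\sum\operatorname{cr}\mathbf a_i$. We require $\varphi$ to send it into $\operatorname{cr}\ge e-1$. For $j=0$, we also require the component with $\operatorname{cr}=e-1$ to be $d_0\mathbf g$. Start with only these prescribed components.

Suppose inductively that $\mathcal E$ takes values in $\operatorname{cr}\ge m$, and let $\mathcal E_m$ be its component with $\operatorname{cr}=m$. When $\mathcal D$ is applied to an element of $\mathcal C$ followed by a word, only $d_0$ lowers the crossing number of the factor in $\mathcal C$. Since $\mathcal D$ commutes with $\mathcal D^2-W$, it follows that $d_0\mathcal E_m=0$.

Replace $\varphi$ by $\varphi-h\mathcal E_m$. This changes $\mathcal E$ by $-d_0h\mathcal E_m=-\mathcal E_m$, plus terms with $\operatorname{cr}>m$. The requirements on $\varphi$ persist. Indeed, $\mathcal E$ sends level $e$ into $\operatorname{cr}\ge e-2$, and for $j=0$ its component with $\operatorname{cr}=e-2$ is $d_0^2\mathbf g=0$.

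By Lemma 3.2, $\operatorname{cr}$ is bounded in each degree of $\mathcal C(t,s)$. So the process stops on each input. Moreover, an operation with $j$ algebra inputs has output with $\operatorname{cr}\ge j-1$ in $\mathcal C$. The gradings of $X$ fix the degree of each coefficient in the tensor product, so only finitely many $j$ contribute.

The cone of $P\boxtimes X\to B\boxtimes X$ is $\mathcal C\boxtimes X$. For any $Y$, the complex $\operatorname{Mor}(Y,\mathcal C\boxtimes X)$ is a finite sum of groups $\mathcal C(s_y,s_x)$. Its differential is $d_0$ plus terms that do not lower $\operatorname{cr}$. The filtration by $\operatorname{cr}-\Delta$ is finite in each degree, and its associated graded differential is $d_0$. So this complex is acyclic. ∎

It follows from representability that $P\boxtimes(\cdot)$ preserves homotopy equivalences. It also commutes, up to homotopy, with taking the cone of multiplication by a homogeneous element of $R$.

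We associate $P$ to a crossing in which the strand from the lower left passes under. To the other crossing we associate the transposed bimodule $\overline P$, determined by
$$\overline P\boxtimes X=(P\boxtimes X^*)^*,$$
where $P$ on the right is taken for the reflected red points. It has the same four types of generators.

### 6.2. Exchanging columns

**Proposition 6.3.** *Let $\lambda$ be a line of $G$ whose adjacent columns contain at most one red point each. Suppose some circle lies below all markings of the left column and above all markings of the right column. Let $G'$ be obtained by exchanging these columns.*

*If both columns contain a red point, then $X(G')\simeq P\boxtimes X(G)$. Otherwise $X(G')\simeq X(G)$.*

**Proof.** If a column has no red point, give it an extra one with variable $1$. Sliding the other red point then identifies both $A'$ and $B$ with $A$. So in all cases it suffices to construct an exact sequence
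$$0\to X(G')\to E\to B\boxtimes X(G)\to0\tag{6.1}$$
with $E$ a contractible type $D$ structure. For then $\operatorname{Cone}(X(G')\to E)$ represents $B\boxtimes X(G)$, and is equivalent to a shift of $X(G')$.

*Step 1: notation.* Call the specialized variable of a square its *value*. Let $\alpha,\beta$ be the products of the values in the left and right columns, and let $u,v$ be their red variables.

Make $\lambda$ into a circle by identifying its ends to a point $\infty$. Let $p(x)$ be the point of $x$ on $\lambda$, or $\infty$ if $\lambda$ is free. A partial rectangle with its left side on $\lambda$ moves $p(x)$ up and covers squares of the right column. One with its right side on $\lambda$ moves $p(x)$ down and covers squares of the left column.

Fix a point $*$ on $\lambda$ just above the separating circle, counting the squares of that row as lying above $*$. Let $l(x)$ be the product of the left values on the arc from $*$ down to $p(x)$. Let $r(x)$ be the product of the right values on the arc from $*$ up to $p(x)$. By the hypothesis on markings:

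- if $\lambda$ is occupied, then $l(x)$ and $r(x)$ are monomials in $R$, and one of them is $1$;
- if $\lambda$ is free, then $l(x)=u^{1/2}$ and $r(x)=v^{1/2}$.

Now multiply the values of the left and right squares at $*$ by $\zeta$ and $\zeta^{-1}$, where $\zeta$ is a new variable of degree zero. Put
$$\xi=\alpha\zeta,\qquad\xi'=\beta\zeta^{-1},\qquad w=\xi+\xi'-\alpha-\beta=(1-\zeta^{-1})(\alpha\zeta-\beta).$$
By Proposition 4.1, we obtain a type $D$ structure over $\mathcal N\otimes R'[\zeta^{\pm1}]$ with curvature $W-w$.

*Step 2: a submodule.* Inside the associated left module, set
$$e_x^-=l(x)\,x,\qquad e_x^+=\zeta^{-1}r(x)\,x,\qquad
\widehat E=\bigoplus_x\big(\Lambda_x^-[w]\,e_x^-\oplus\Lambda_x^+[w]\,e_x^+\big).$$
Here $\Lambda^\pm_x=A'(\cdot,s_x^\pm)$, with $s_x^\pm=s_x$ if $\lambda$ is occupied. The sum is direct, because $1,\zeta^{-1}$ is a basis of $R'[\zeta^{\pm1}]$ over $R'[w]$. We show that the differential preserves $\widehat E$.

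Let $m^+(x)$ and $m^-(x)$ be the products of the values in both columns, on the arcs from $*$ up and down to $p(x)$ respectively. Then
$$\xi\,e^+_x=m^+(x)\,e^-_x,\qquad \xi'\,e^-_x=m^-(x)\,e_x^+ .\tag{6.2}$$
If $\lambda$ is occupied, then $m^\pm(x)\in R$. If $\lambda$ is free, then $m^\pm(x)\in(uv)^{1/2}R$, and $(uv)^{1/2}\Lambda_x^\pm\subset\Lambda_x^\mp$. Since $\xi+\xi'\in R[w]$, both $\xi$ and $\xi'$ preserve $\widehat E$.

Let $G^-$ be the grid in which $\lambda$ is pushed left, past all markings and red points of the two columns. Its coefficients lie in $A'(s_x^-,s_y^-)$. With respect to the elements $e^-$, a partial rectangle from $x$ to $y$ has its coefficient in $G^-$, multiplied by

- $\xi$, if it moves $p(x)$ down through $*$;
- $\xi^{-1}$, if it moves $p(x)$ up through $*$;
- $1$ otherwise.

Only the second case needs attention. There the coefficient in $G^-$ contains the factor $m^+(y)$, and (6.2) replaces $\xi^{-1}m^+(y)e_y^-$ by $e_y^+$.

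If $\lambda$ is free in $y$, this uses up a factor $(uv)^{1/2}$. That is exactly the factor saved when the strand arriving from the right stops at $s_y^+$ instead of $s_y^-$. So the remaining coefficient lies in $A'(s_x^-,s_y^+)$.

The argument for $e_x^+$ is symmetric: push $\lambda$ to the right, use $\xi'$, and interchange up and down.

*Step 3: contractibility.* Thus $\widehat E$ is a type $D$ structure over $A'[w]$ with curvature $W-w$. Let $E=\widehat E/w\widehat E$. Write the differential of $\widehat E$ as $\partial_0+w\partial_1+\cdots$. The coefficient of $w$ in its square gives
$$\partial_0\partial_1+\partial_1\partial_0=-1,$$
so $E$ is contractible. This is the usual null-homotopy of a derivative of the potential of a matrix factorization; compare [KR].

*Step 4: the exact sequence.* Setting $\zeta=1$ kills $w$, and sends $e_x^-$ and $e_x^+$ to $l(x)x$ and $r(x)x$. By Step 1 and Lemma 6.1, this maps $E$ onto $B\boxtimes X(G)$. The kernel is $\bigoplus_xA'(\cdot,s_x)\,k_x$, where
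$$k_x=r(x)e_x^--l(x)e_x^+=l(x)r(x)(1-\zeta^{-1})\,x .$$
Since $w=0$ in $E$, the variable $\zeta$ acts on $k_x$ as $\beta/\alpha$.

Suppose a partial rectangle moves $p(x)$ down to $p(y)$, along an arc whose left and right values have products $L$ and $L'$.

- If the arc misses $*$, then $l(y)r(y)=l(x)r(x)\,L/L'$, and the rectangle carries the factor $L$.
- If the arc contains $*$, then $l(y)r(y)=l(x)r(x)\,L\beta/(L'\alpha)$, and the rectangle carries $L\zeta=L\beta/\alpha$.

In both cases, its factor with respect to the basis $k$ is $L'$. Upward moves are symmetric. Rectangles with no side on $\lambda$ are unaffected.

So the values in the two columns have been exchanged, and the kernel is $X(G')$. This is (6.1). ∎

## 7. Comparing the knot invariants

Let $Y_t$ be $P$ or $\overline P$, according to the type of the $t$-th crossing, and let $X_t=Y_t\boxtimes X_{t-1}$. The differential on $M\boxtimes X_c$ has square
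$$\sum_{\text{rows}}u_qu_{q'}-\sum_jU_jV_j.$$
This vanishes once the $V$-variables on each component are identified. The result is the complex $C(D)$ of the introduction. To compare it with $\mathrm{CFL}(L)$, choose one $U_j$ on each component.

### 7.1. The link Floer complex

**Proof of Theorem 1.1.** We construct marked annular grids $H_t$ with three properties:

1. Each column contains at most one red point.
2. The tangle of $H_t$ consists of the cups and the first $t$ crossings.
3. $X(H_t)$ is homotopy equivalent to the result of repeatedly adjoining a variable $U'$ to $X_t$ and taking the cone of $U'-U$, where $U$ is an earlier variable on the same arc.

To obtain $H_0$, stabilize each column of $G_0$ and apply Proposition 4.3.

Suppose the next crossing is of type $P$, between red points $i$ and $i+1$. Stabilize the column containing red point $i$, with that point to the right of the new line. The only marking in its new column lies in the top inner row.

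Move this column to the right by exchanges, first past any columns without red points, and then past the column of red point $i+1$. Proposition 6.3 applies to each exchange. Only the last one changes the tangle. It passes the horizontal segment in the top row under the vertical segment of strand $i+1$, which adds the required crossing.

Propositions 4.3 and 6.3 give property (3), since $P$ preserves equivalences and commutes with the cones. For a crossing of the other type, reflect this argument and use (4.2).

By Proposition 5.1, $M\boxtimes X(H_c)$ is the complex of a grid diagram for $L$. By (3), it is homotopy equivalent to the tensor product of $C(D)$ with a Koszul complex on the elements $U'-U$. Over the variables of $C(D)$, that Koszul complex is homotopy equivalent to the ground ring. Thus $\mathrm{CFL}(L)\simeq C(D)$.

All maps are homogeneous. The relative gradings on a grid complex are determined by the degrees of the variables and the homogeneity of its differential, so they are the usual ones. ∎

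For example, take $n=1$ and no crossings. Then $C(D)$ has two generators, with $\partial x=(U_1-U_0)y$ and $\partial y=0$. This is homotopy equivalent to $\mathbb Z[U,V]$, as it should be for the unknot.

### 7.2. Kauffman states

Let $D$ represent a knot, and mark its last cap. A *Kauffman state* chooses a quadrant at each crossing, so that the two regions adjacent to the marked cap are never chosen and every other region is chosen once.

**Proof of Theorem 1.2.** Let $U$ be the variable of the $O$ among red points $2n-1$ and $2n$ at the top of the braid. Put $\overline C=C(D)/(U,V)$. This is a complex of free abelian groups, of finite rank in each $\Delta$-degree.

*Step 1: generators.* Call $I_0$ and $I_{2n}$ the *outer* intervals. Each generator of $X_0$ occupies at least one of them, and no crossing moves a point out of an outer interval. The interval $I_{2n+1}$ is never occupied.

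Let $Z_0$ be spanned by the generators of $X_c$ that occupy $I_1,I_3,\dots,I_{2n-3}$ and $I_0$. Define $Z_{2n}$ in the same way, using $I_{2n}$ in place of $I_0$. Such a generator begins at the bottom with $I_2,I_4,\dots,I_{2n-2}$ occupied, and never moves a point into an outer interval.

Reading upwards, interpret an occupied interval as a region that has already been chosen or is forbidden. At a crossing above an unoccupied interval, the lower quadrant must be chosen. This is the generator $\mathbf S$. Otherwise we choose the upper quadrant or an available side quadrant. These are the generators $\mathbf N,\mathbf W,\mathbf E$.

The final configuration says that the regions under the unmarked caps have been chosen, and that the two excluded regions have not. So each of $Z_0$ and $Z_{2n}$ has a basis indexed by the Kauffman states.

*Step 2: a filtration.* The pairs $\{U_j,V_j\}$ and the rows of $M$ are two matchings on the $2n+2$ variables. Since $D$ is a knot, they form a single cycle. Hence every vector with coordinate sum zero is a difference $\chi-\chi'$, where $\chi$ sums to zero on each row and $\chi'$ sums to zero on each pair $\{U_j,V_j\}$. Apply this to
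$$(1,\dots,1,\ 1-n,\ 1-n,\ 0,\ 0).$$

Using the second term of (4.1), $\chi$ defines a grading on $M$ that is preserved by $\partial_M$. The Alexander gradings give a grading $\chi'$ on the generators of $X_c$. Let $\nu(x)$ be the number of points of $s_x$ in $I_{2n-1}$. Define, on the monomial basis of $\overline C$,
$$F(m\otimes x)=\chi(m)+\chi'(x)-\tfrac n2\,\nu(x).$$

In $\overline C$, a strand can pass red point $2n-1$ only leftwards, and red point $2n$ only rightwards. Each such passage lowers $\nu$ by one. Therefore a term $\mathbf a$ of the differential of $X_c$ that acts non-trivially raises $F$ by
$$\operatorname{wt}_1(\mathbf a)+\dots+\operatorname{wt}_{2n}(\mathbf a).$$

The associated graded differential thus consists of $\partial_M$ and the terms whose weight involves only $U_0$ and $V_0$. This complex splits according to which of $I_1,\dots,I_{2n-1}$ are occupied.

*Step 3: contractible summands.* Suppose $I_{2j-1}$ is unoccupied for some $j<n$. Before specializing variables, the differential just described has square
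$$\sum_{i<n}u_{2i-1}u_{2i}-U_0V_0 .$$
It involves $u_{2j-1}$ and $u_{2j}$ only through their product. Differentiating with respect to that product gives a contraction.

At most $n-1$ of the intervals $I_1,\dots,I_{2n-1}$ are occupied. So only the summand coming from $Z_0\oplus Z_{2n}$ remains.

*Step 4: the auxiliary cup.* The Alexander grading of the auxiliary cup vanishes on all generators of $X_c$. So, modulo $U_0V_0$, the remaining terms have one of two forms. They have weight zero, or they move the outer point across red points $2n+1$ and $2n+2$.

Terms of weight zero make $Z_0$ and $Z_{2n}$ into complexes. The others give chain maps between them in both directions. The term $-U_0V_0$ in (3.1) shows that these maps are homotopy inverse, up to sign.

In $\overline C$, one of the two moves acts by $U_0$ and the other by zero. The remaining summand is therefore
$$\overline M\otimes_{\mathbb Z}\operatorname{Cone}(U_0\theta),$$
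where $\theta$ is a homotopy equivalence between $Z_0[U_0]$ and $Z_{2n}[U_0]$. Here $\overline M$ is $M(s)$ for either of the two configurations, with $V=0$, over the polynomial ring in the $U$-variables of rows $1,\dots,n-1$.

The cone deformation retracts onto the target of $\theta$ modulo $U_0$. This is free on the Kauffman states.

*Step 5: the caps.* We show that $\overline M\simeq\mathbb Z$. For a generator of $M(s)$, let $\varepsilon_j\in\{0,1\}$ record on which side of row $j$ the point in $I_{2j-1}$ lies.

A rectangle changes $\varepsilon_j$ exactly when it contains just one marking of row $j$. Normalize so that the $O$ changes $\varepsilon_j$ from $0$ to $1$. The $X$ then changes it back.

Unmarked rectangles define complexes $M_\varepsilon$, one for each $\varepsilon\in\{0,1\}^{n-1}$. Consider the coefficient of $u_{2j-1}u_{2j}$ in $\partial_M^2$. It shows that the rectangles containing only the $O$ of row $j$ give a homotopy equivalence between adjacent $M_\varepsilon$.

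One of the $M_\varepsilon$ requires the point in $I_{2j-1}$ to lie on one of the lowest $j$ circles, for every $j$. It has a single generator. So every $M_\varepsilon$ is homotopy equivalent to $\mathbb Z$.

In $\overline M$, let $m_j$ be the exponent of the $U$-variable of row $j$, minus $\varepsilon_j$. The differential preserves each $m_j$. A summand with some $m_j\ge0$ is filtered by cones of the equivalences above, so it is acyclic. The only other summand is $M_{(1,\dots,1)}$. Hence $\overline M\simeq\mathbb Z$.

*Step 6: perturbation.* We have a homogeneous deformation retraction of the associated graded complex of $\overline C$ onto the free abelian group on Kauffman states. Apply the homological perturbation lemma twice, first to the terms that raise $F$, and then to the terms divisible by $U$ or $V$.

Both series terminate, since $C(D)$ has finite rank in each $\Delta$-degree. This gives the retraction over $\mathbb Z[U,V]$. Theorem 1.1 identifies its homotopy type. ∎

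## 8. Further remarks

The complex $C(D)$ has at most $(n+1)!\,3^c$ generators over its polynomial ring. As in [OS1], each $X_t$ may be replaced by a smaller equivalent type $D$ structure before the next crossing is added. The large grids $H_t$ occur only in the proof. I have not implemented the algorithm.

Every link has a plat diagram, but I have not constructed bimodules for cups and caps in the middle of a diagram. The higher operations of $P$ are specified by a recursion, not by a closed formula. The comparison with [OS1] is between the final complexes, not between individual bimodules.

Over $\mathbb Z$, the identification is with the invariant of [MOST]. For the relation between its signs and orientations of holomorphic moduli spaces, see [Sa2].

## References

[ALR] M. Aganagic, E. LePage and M. Rapčák, *Homological link invariants from Floer theory*, arXiv:2305.13480.

[DM] C. Douglas and C. Manolescu, *On the algebra of cornered Floer homology*, J. Topol. 7 (2014).

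[Ga] É. Gallais, *Sign refinement for combinatorial link Floer homology*, Algebr. Geom. Topol. 8 (2008).

[Ha] J. Hanselman, *A curve-based survey of knot Floer homology and concordance invariants*, arXiv:2609.17739.

[Kh] I. Khan, *Koszul dual $\mathcal A_\infty$ algebras for star-shaped diagrams*, Parts 1 and 2, arXiv:2408.01564 and arXiv:2510.12575.

[Kv] M. Khovanov, *How to categorify one-half of quantum $gl(1|2)$*, Banach Center Publ. 103 (2014).

[KR] M. Khovanov and L. Rozansky, *Matrix factorizations and link homology*, Fund. Math. 199 (2008).

[LOT] R. Lipshitz, P. Ozsváth and D. Thurston, *Slicing planar grid diagrams: a gentle introduction to bordered Heegaard Floer homology*, Proceedings of the Gökova Geometry–Topology Conference 2008.

[MR] A. Manion and R. Rouquier, *Higher representations and cornered Heegaard Floer homology*, arXiv:2009.09627.

[MO] C. Manolescu and P. Ozsváth, *Heegaard Floer homology and integer surgeries on links*, arXiv:1011.1317.

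[MOS] C. Manolescu, P. Ozsváth and S. Sarkar, *A combinatorial description of knot Floer homology*, Ann. of Math. 169 (2009).

[MOST] C. Manolescu, P. Ozsváth, Z. Szabó and D. Thurston, *On combinatorial link Floer homology*, Geom. Topol. 11 (2007).

[OS1] P. Ozsváth and Z. Szabó, *Bordered knot algebras with matchings*, Quantum Topol. 10 (2019).

[OS2] P. Ozsváth and Z. Szabó, *Algebras with matchings and knot Floer homology*, arXiv:1912.01657.

[OS3] P. Ozsváth and Z. Szabó, *The pong algebra*, arXiv:2212.11885.

[PV] I. Petkova and V. Vértesi, *Combinatorial tangle Floer homology*, Geom. Topol. 20 (2016).

[Sa1] S. Sarkar, *Grid diagrams and shellability*, Homology Homotopy Appl. 14 (2012).

[Sa2] S. Sarkar, *A note on sign conventions in link Floer homology*, Quantum Topol. 2 (2011).

[So] P. Sorya, *Computing the knot Floer complex of knots of thickness one*, preprint.

[We] B. Webster, *Knot invariants and higher representation theory*, Mem. Amer. Math. Soc. 250 (2017).
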